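\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\title[A phase transition at tail exponent $7/2$]{A phase transition at tail exponent $7/2$\\ in entropy-controlled last-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

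\begin{abstract}
We study the energy-entropy variational problem for weights with tail exponent $\alpha\in(2,5)$. In this range the Flory argument attributes the fluctuations to the few largest weights. We prove that the range contains a phase transition at $\alpha=7/2$. For $\alpha<7/2$ the largest weights determine the passage time and the geodesic on the scale of their fluctuations, and every scaling limit of the passage time is a function of the limiting Poisson field of weights. For $\alpha>7/2$ this is false, although the Flory exponents remain correct. There, resampling a fraction of order $n^{-(2\alpha-7)/(2\alpha-1)}$ of the bounded weights changes both quantities by the order of their fluctuations, with positive probability. Consequently no variational problem built on the Poisson field alone, however renormalized, describes the joint limit of the weights and the passage time.
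\end{abstract}

\maketitle

\section{Introduction: the energy-entropy problem beyond $\alpha=2$}

We start from the variational problem of Berger and Torri \cite{BT1}. One is given a Poisson process $\cP$ of weighted points in $[0,1]\times\R$, with intensity proportional to $w^{-\alpha-1}dw\,dt\,dx$. A path $\gamma$ earns the total weight $\pi(\gamma)$ of the points it visits, and pays an entropy $\ent(\gamma)$ proportional to $\int\gamma'(t)^2dt$. The optimal value is
\begin{equation}\label{eq:BT}
\sup_\gamma\big\{\pi(\gamma)-\ent(\gamma)\big\}.
\end{equation}
It is finite for $\alpha\in(1/2,2)$ \cite{BT1}, and it is a scaling limit of the directed polymer in a heavy-tailed environment \cite{BT2}, as Dey and Zygouras had conjectured \cite{DZ}. Limits of the same kind were obtained earlier by Hambly and Martin \cite{HM} and by Auffinger and Louidor \cite{AL}. In all these results a bounded number of weights fix the outcome up to a small error, and the limit is a function of $\cP$.

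The range $\alpha\in(2,5)$ lies between these results and the KPZ class. The passage time now grows linearly with the length $n$, and the contribution of the small weights has to be subtracted. Suppose that the optimal path wanders by $n^\xi$. The largest weight within reach is of order $n^{(1+\xi)/\alpha}$, and the entropy is of order $n^{2\xi-1}$. Equating the two gives the Flory exponents
\begin{equation}\label{eq:flory}
\chi=\frac3{2\alpha-1},\qquad \xi=\frac{\alpha+1}{2\alpha-1}
\end{equation}
for the passage time and for the path; see Biroli, Bouchaud and Potters \cite{BBP}, and \cite{GLBR} for simulations. The endpoint $\alpha=2$ is studied in \cite{GGN,BSV}, and \cite{GGN} describes the range $(2,5)$ as open. Since the argument credits the largest weights with the fluctuations, it suggests that a renormalized version of \eqref{eq:BT} is the limit for all $\alpha\in(2,5)$.

This article shows that the picture is only partly right. The exponents \eqref{eq:flory} are correct on the whole range. But the largest weights determine the fluctuations when $\alpha<7/2$, and do not when $\alpha>7/2$. In the second case the limit contains randomness that comes from weights of vanishing rescaled size. The threshold has a simple explanation. The optimal path collects of order $n$ bounded weights, whose sum fluctuates by $\sqrt n$, and $\sqrt n$ overtakes $n^\chi$ at $\alpha=7/2$. Beyond that point the bounded weights do not change the exponent, because the path adapts to them. They do change which path is optimal.

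Several of our tools come from earlier work. The shear invariance of Poissonian models is used as in Bakhtin, Cator and Khanin \cite{BCK}. Our integration by parts along spatial translations is a Poissonian, zero-temperature analogue of the Gaussian identity of Gu and Quastel \cite{GQ}. The link between fluctuations and the overlap of perturbed optimizers is due to Chatterjee \cite{Ch}. The idea that a geodesic is stable until the perturbation of the passage time reaches its standard deviation, and that this is proved by excluding near ties at every scale, is that of Ganguly and Hammond \cite{GH} for Brownian last-passage percolation.

We do not prove that the subsequential limits are unique, and we leave the value $\alpha=7/2$ open. Our model has zero temperature and Poissonian positions. The proofs rely on its shear invariance and do not cover the square lattice.

\subsection{Organization of the article}
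Section~\ref{sec:main} defines the model and states the results: the scales in Theorem~\ref{thm:scales}, the transition in Theorem~\ref{thm:main}, and its consequence for scaling limits in Corollary~\ref{cor:limit}. They are proved in Sections~\ref{sec:scales}, \ref{sec:transition} and \ref{sec:limit} respectively.

\section{Main results}\label{sec:main}

\subsection{The model and its scales}
Let $\H=\Z+\frac12$, and call the sets $\{t\}\times\R$, $t\in\H$, \emph{lines}. We write $dz$ for counting measure times Lebesgue measure on $\H\times\R$. The environment $\eta$ is a Poisson process of points $z\in\H\times\R$ with weights $w\ge1$. Its intensity is $dz\,\mu(dw)$, where $\mu([w,\infty))=w^{-\alpha}$ for $w\geq1$.

For $a=(r,x)$ and $b=(t,y)$ with $r<t$ in $\frac12\Z$, set
\begin{equation}
T(a,b)=\max_{\gamma:\,a\to b}\big\{\pi(\gamma)-\ent(\gamma)\big\},\qquad \ent(\gamma)=\int_r^t\gamma'(u)^2du .
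\end{equation}
Here $\pi(\gamma)$ is the total weight of the points of $\eta$ on the graph of $\gamma$ whose time lies strictly between $r$ and $t$. A maximizer is called a \emph{geodesic}. It is piecewise linear, and for fixed $a,b$ it is a.s.\ unique. We write $T_n$ and $\gamma_n$ for the passage time and the geodesic from $(0,0)$ to $(n,0)$. Up to constants, this is \eqref{eq:BT} with fixed endpoints, discrete time, and a lower cutoff on the weights.

The first result identifies the scales on which the transition takes place.

\begin{theorem}\label{thm:scales}
Let $\alpha\in(2,5)$. There are constants $f$ and $C$ such that for all $n\ge1$ and $k\ge1$,
\begin{equation}\label{eq:scales}
\E|T_n-fn|\le Cn^\chi,\qquad \P\big(\max|\gamma_n|>kn^\xi\big)\le Ck^{-5/2}.
\end{equation}
Both scales are attained: for every $k$, the probabilities $\P(T_n-fn\ge kn^\chi)$ and $\P(\gamma_n(n/2)\ge kn^\xi)$ have a positive lower limit as $n\to\infty$.
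\end{theorem}

\subsection{The transition}
For $u\ge1$, let $\tilde\eta$ be obtained from $\eta$ by keeping the points of weight larger than $u$ and replacing the others by an independent copy. Let $\tilde T_n$ and $\tilde\gamma_n$ be the corresponding passage time and geodesic. The following is our main result.

\begin{theorem}\label{thm:main}
\emph{(i)} Let $2<\alpha<7/2$. There is $C$ such that for $1\le u\le n^\chi$ and $t\in[0,n]$,
\[
\frac{\E|T_n-\tilde T_n|}{n^\chi}\le C\Big(\frac u{n^\chi}\Big)^{\frac{7-2\alpha}6},\qquad
\frac{\E|\gamma_n(t)-\tilde\gamma_n(t)|}{n^\xi}\le C\Big(\frac u{n^\chi}\Big)^{\frac{7-2\alpha}{12}} .
\]

\emph{(ii)} Let $7/2<\alpha<5$. There are $c>0$ and $w_0$ such that for all large $n$ and all $u\ge w_0$,
\[
\P\big(|T_n-\tilde T_n|\ge cn^\chi\big)\ge c,\qquad
\P\big(|\gamma_n(n/2)-\tilde\gamma_n(n/2)|\ge cn^\xi\big)\ge c .
\]
The same bounds hold if one resamples only a fraction $\delta n^{-(2\alpha-7)/(2\alpha-1)}$ of the points of weight at most $w_0$, for a suitable constant $\delta>0$.
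\end{theorem}

\begin{remark}
A box of size $n\times n^\xi$ contains about $\eps^{-\alpha}$ weights larger than $\eps n^\chi$. Part (i) says that boundedly many weights determine the fluctuations to any prescribed accuracy. Part (ii) says that knowing every weight above a fixed constant is not enough.
\end{remark}

\subsection{Application: scaling limits}
Let $\cP_n$ be the image of the part of $\eta$ with times in $[0,n]$ under $(t,x,w)\mapsto(t/n,\,x/n^\xi,\,w/n^\chi)$. Since $\alpha\chi=1+\xi$, it converges to the Poisson process $\cP$ of intensity $\alpha w^{-\alpha-1}dw\,dt\,dx$. By Theorem~\ref{thm:scales}, the triple
\[
\big(n^{-\chi}(T_n-fn),\ n^{-\xi}\gamma_n(n/2),\ \cP_n\big)
\]
is tight.

\begin{corollary}\label{cor:limit}
Let $(\cT,\mathcal X,\cP)$ be any subsequential limit in law of this triple. If $2<\alpha<7/2$, then $\cT$ is a.s.\ equal to a measurable function of $\cP$. If $7/2<\alpha<5$, then neither $\cT$ nor $\mathcal X$ is.
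\end{corollary}

\section{Proof of Theorem~\ref{thm:scales}}\label{sec:scales}

\subsection{Ideas of the proof}
We bound the variance of the spatial increments of $T$ by induction on the duration. An integration by parts expresses this variance through the places where two geodesics are about to merge. A heavy point planted near such a place forces them to merge, and this can happen only once. That bounds the contribution of the weights of size $w$ in terms of the width of the set of nearly optimal points. The width is supplied by the induction hypothesis at a smaller scale. For $\alpha<5$ the contributions of the small scales form a geometric series, and the induction closes.

\subsection{Preliminaries}
In this section $\mu$ is any \emph{admissible} intensity: a measure with a density on $[1,\infty)$ such that $\frac12w^{-\alpha}\le\mu([w,\infty))\le2^\alpha w^{-\alpha}$ for $w\ge1$. This generality is needed in Section~\ref{sec:transition}. Constants, including those implicit in $\lesssim$, depend only on $\alpha$.

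We use the Mecke formula \cite[Chapter 4]{LP},
\[
\E\sum_{(z,w)\in\eta}G\big(z,w,\eta\setminus z\big)=\iint\E\, G(z,w,\eta)\,dz\,\mu(dw).
\]
On each line, $\sup(w-cx^2)_+$ over the points has finite moments of every order below $\alpha-\frac12$. Hence passage times and entropies of geodesics are integrable. We set $e(n)=\E T_n$, and note that $e(1)\lesssim1$.

For any deterministic function $g$, the \emph{shear} $(t,x)\mapsto(t,x+g(t))$ preserves the law of $\eta$, and so does time reversal. Taking $g$ affine shows that, for fixed times $r<t$, the field
\[
Y\big((r,x),(t,y)\big)=T\big((r,x),(t,y)\big)+\frac{(y-x)^2}{t-r}
\]
is stationary in $(x,y)\in\R^2$.

Two paths that cross can exchange their ends. Omitting the times, this gives
\begin{equation}\label{eq:quad}
T(x,y)+T(x',y')\ge T(x,y')+T(x',y)\qquad\text{for }x\le x',\ y\le y'.
\end{equation}
Let $a$ range over a horizontal interval with ends $a_-,a_+$, and $a'$ over a later one with ends $a'_-,a'_+$. Let $z,z_1$ be two points at the same intermediate time. By \eqref{eq:quad},
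\begin{equation}\label{eq:corner}
T(a,z_1)+T(z_1,a')-T(a,z)-T(z,a')
\end{equation}
is largest at $(a_+,a'_+)$ if $z_1$ is to the right of $z$, and at $(a_-,a'_-)$ otherwise. Maximizing over $z_1$, we see that the \emph{slack} $\Gamma(a,a';z)=T(a,a')-T(a,z)-T(z,a')\ge0$ satisfies
\begin{equation}\label{eq:slack}
\Gamma(a,a';z)\le\max_\pm\Gamma(a_\pm,a'_\pm;z).
\end{equation}

\subsection{Integration by parts}
Let $b=(n,0)$. For a compact interval $J$, possibly a single point, put $M_n(J)=\max_{x\in J}Y((0,x),b)$. Fix $J$, write $F=M_n(J)$, and for $z$ with time in $(0,n)$ let
\[
P(z)=\max_{x\in J}\big\{T((0,x),z)+x^2/n\big\},\qquad s(z)=F-P(z)-T(z,b)\ge0 .
\]
Adding a point $(z,w)$ to $\eta$ increases $F$ by $(w-s(z))_+$. For $d>0$, let $F^d,P^d,s^d$ be the same objects for the interval $J+d$.

The function $D_t(y)=P^d(t,y)-P(t,y)$ is continuous, and it is nondecreasing by \eqref{eq:quad}. On each line, $s-s^d$ equals $D_t$ plus a constant. Define
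\[
N_d(w)=\sum_{t\in\H\cap(0,n)}\int\ind\big\{s(t,y)<w,\ s^d(t,y)<w\big\}\,dD_t(y).
\]
Each term of the sum is at most $2w$.

\begin{lemma}\label{lem:ibp}
For every $d>0$,
\[
\E(F^d-F)^2\le2d\,\sup_{d'>0}\int w\,\E N_{d'}(w)\,\mu(dw).
\]
In particular $\E(F^d-F)^2\le C_*nd$ for a constant $C_*\ge1$.
\end{lemma}

\begin{proof}
The variable $F^d$ is $F$ evaluated in the environment sheared by $g(t)=-d(1-t/n)$. Hence it is locally Lipschitz in $d$, and for a.e.\ $d$
\[
\partial_dF^d=-\sum_{z\in\eta}(1-t_z/n)\,\partial_zF^d,
\]
where $\partial_z$ is the derivative in the spatial position of $z$. The law of $\sum_z|\partial_zF^d|$ does not depend on $d$. For $d=0$ this sum is at most $C_n$ times the square root of the entropy of the maximizer, so it is in $L^2$. This justifies the identity $\partial_d\E(F^d-F)^2=2\E[(F^d-F)\partial_dF^d]$ and the use of the Mecke formula.

Fix a line and a weight $w$, and put $\phi=(w-s)_+$ and $\psi=(w-s^d)_+$. These are compactly supported Lipschitz functions of $y$. In the Mecke formula, the line and the weight contribute
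\[
\int\big(F^d-F+\psi-\phi\big)\,d\psi=-\int\phi\,d\psi=-\int\min(\phi,\psi)\,d(\psi-\phi).
\]
For the last equality, note that $\phi\,d\psi-\min(\phi,\psi)\,d(\psi-\phi)$ is the differential of the function equal to $\phi^2/2$ where $\phi\le\psi$ and to $\phi\psi-\psi^2/2$ elsewhere. Where $\min(\phi,\psi)>0$ we have $d(\psi-\phi)=dD_t$. The sum over the lines is therefore at most $wN_d(w)$ in absolute value. The last claim follows from $N_d(w)\le2wn$ and $\alpha>2$.
\end{proof}

\subsection{The induction hypothesis}
Let $\kappa=2\chi-\xi=\frac{5-\alpha}{2\alpha-1}\in(0,1)$. For $A\ge1$, to be chosen below, define
\[
q(m)=\min(C_*m,\,Am^\kappa),\qquad \ell(m)=\big(m^2q(m)\big)^{1/3},\qquad \sigma(m)=\big(mq(m)^2\big)^{1/3}.
\]
Then $\ell^2/m=\sigma$ and $\sigma^2/\ell=q$. The three functions increase, and their ratios to $m$ do not. The ratio $q(m)/m^\kappa$ is nondecreasing and at least $1$. The inequality $q(m)\ge m^\kappa$ can be rewritten as
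\begin{equation}\label{eq:area}
m\,\ell(m)\le\sigma(m)^\alpha .
\end{equation}
For fixed $A$ we have $\ell(m)\asymp m^\xi$ and $\sigma(m)\asymp m^\chi$. Our hypothesis is
\begin{equation*}
(\mathrm H_m)\qquad \E\big(M_m(J+d)-M_m(J)\big)^2\le d\,q(m)\quad\text{for all $d>0$ and all $J$ with }|J|\le\ell(m).
\end{equation*}

\begin{proposition}\label{prop:H}
If $A$ is large enough, then $(\mathrm H_m)$ holds for every integer $m\ge1$.
\end{proposition}

The proof needs four lemmas. \emph{The constants in them do not depend on $A$.} Put $X_m(x)=Y((0,x),(m,0))-Y((0,0),(m,0))$. By the symmetries, the increments of $Y$ in either endpoint, over any integer time interval of length $m$, have the law of $X_m$.

\begin{lemma}\label{lem:cons}
Assume $(\mathrm H_m)$ and $(\mathrm H_r)$, where $1\le r\le m$. For all $k\geq1$:
\begin{enumerate}
\item[(a)] $\P\big(\exists\,|x|\ge k\ell(m):\ X_m(x)\ge x^2/2m\big)\lesssim k^{-5/2}$.
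\item[(b)] $0\le e(m+r)-e(m)-e(r)\lesssim(r\,q(m)^2)^{1/3}\le\sigma(m)$.
\item[(c)] Fix $a_+,a'_+$ at integer times $t-m$ and $t+r$, or $t-r$ and $t+m$. Let $x_0$ be the position at time $t$ of the segment joining them. The probability that some geodesic starts to the left of $a_+$, ends to the left of $a'_+$, and is to the right of $x_0+k\ell(m)$ at time $t$, is $\lesssim k^{-5/2}$. The mirror statement also holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=q(m)$ and $M=M_m$. Let $I$ be an interval of length $h\le\ell(m)$, with halves $I_1,I_2$. Then
\[
M(I)=\tfrac12\big(M(I_1)+M(I_2)\big)+\tfrac12|M(I_1)-M(I_2)|.
\]
Iterate this identity and use the continuity of $Y$. We find that $M(I)$ is the average of $Y$ over $I$, plus a series whose $j$-th term has $L^2$ norm at most $(2^{-j}hq)^{1/2}$. Hence $\|M(I)-M(\{x\})\|_2\lesssim(hq)^{1/2}$ for $x\in I$. Now cut $[-2^jh,2^jh]$ into intervals of length $h$, and chain their endpoints dyadically. Each of the $O(j+1)$ levels costs $O((2^jhq)^{1/2})$ in $L^2$, so
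\[
\Big\|\max_{|x|\le2^jh}X_m(x)\Big\|_2\lesssim(j+1)(2^jhq)^{1/2}.
\]
Choose $h=(r^2q)^{1/3}$, so that $h^2/r=(hq)^{1/2}=(rq^2)^{1/3}=:U$. For $2^{j-1}h\le|x|\le2^jh$ we have $x^2/2r\ge4^jU/8$. On this range, the maximum of $X_m(x)-x^2/2r$ is nonnegative with probability $\lesssim(j+1)^22^{-3j}$, and its positive part has mean $\lesssim(j+1)^22^{-j}U$. Summing over $j$ with $r=m$ gives (a). It also gives
\[
\E\max_x\big(X_m(x)-x^2/2r\big)\lesssim U.
\]
This bound, and the same bound for $X_r$, give (b) when we split $T_{m+r}$ at time $m$.

For (c), suppose that the geodesic passes through $z_1=(t,x_0+x)$ with $x\ge k\ell(m)$, and let $z=(t,x_0)$. Then \eqref{eq:corner} is nonnegative for its endpoints, hence also for $(a_+,a'_+)$. So two increments of $Y$ over distance $x$ have sum at least $x^2/m+x^2/r$, and (a) applies to one of them.
\end{proof}

Fix an integer $\tau$. The \emph{cells} are the intervals $[c\,\ell(\tau),(c+1)\ell(\tau)]$, $c\in\Z$. For a path $\gamma$ put $c_i=\lfloor\gamma(i\tau)/\ell(\tau)\rfloor$. A \emph{gate} is a pair of cells at times $(i-1)\tau$ and $(i+1)\tau$, and its \emph{slab} is the time interval between them. The $i$-th gate of $\gamma$ is $(c_{i-1},c_{i+1})$.

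\begin{lemma}\label{lem:peierls}
There is $p_0>0$ with the following property. Assume $(\mathrm H_\tau)$. Suppose that each gate is declared bad on an event of probability at most $p_0$ that depends only on the points in its slab. Fix $j$ and integers $K,L\ge1$. The probability that some geodesic on $[j\tau,(j+K+1)\tau]$ has $|c_j|,|c_{j+1}|\le L$ and all its $K$ gates bad is at most $9L^2e^{-K}$.
\end{lemma}

\begin{proof}
The sequence $(c_i)$ is determined by $c_j,c_{j+1}$ and the numbers $k_i=2c_i-c_{i-1}-c_{i+1}$. Fix such a sequence. Let $E_i$ be the event that its $i$-th gate is bad and that some geodesic across this gate visits the cell $c_i$ at time $i\tau$. By Lemma~\ref{lem:cons}(c), $\P(E_i)\le\min\{p_0,C(1+|k_i|)^{-5/2}\}$. The $E_i$ with $i$ of a given parity are independent, so $\P(\bigcap E_i)\le\prod\P(E_i)^{1/2}$. Finally, $\sum_k\min\{p_0,C(1+|k|)^{-5/2}\}^{1/2}\le1/e$ if $p_0$ is small.
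\end{proof}

\subsection{Planting heavy points}
In the next two lemmas we assume $(\mathrm H_m)$ for all $m<n$. We take $J=[0,h]$ with $h\le\ell(n)$, and an integer $\tau$ with $4\le\tau\le n/2$. We put
\[
w=\sigma(\tau),\qquad K=\lceil K_0\log(2n/\tau)\rceil,
\]
where $K_0$ is a large constant. For $z$ at time $t$, and a large constant $\Theta$, let
\[
Z(z)=\big\{z'=(r,x)\in\H\times\R:\ t<r<t+K\tau,\ \ \Gamma(z,b;z')\le\Theta w\big\}.
\]

\begin{lemma}\label{lem:width}
With probability at least $1-\tau/n$, every $z$ with time in $\frac12\Z\cap(0,n-K\tau)$ and $s(z)\le w$ satisfies $|Z(z)|\ge\tau\ell(\tau)/4$.
\end{lemma}

\begin{proof}
We first locate the points of small slack. Let $r\in(0,n)$ be an integer, $x_0=\ell(n)$ and $x>0$. Since $J$ lies to the left of $x_0$, \eqref{eq:quad} bounds $P(r,x_0+x)-P(r,x_0)$ by the corresponding increment of $T((0,x_0),\cdot)$. As $s(r,x_0)\ge0$, we get
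\[
s(r,x_0+x)\ge\frac{x^2}r-X(x)+\frac{x^2}{n-r}-X'(x),
\]
where $X,X'$ have the laws of $X_r,X_{n-r}$. The same holds to the left of $0$. By Lemma~\ref{lem:cons}(a), the probability that $s(r,y)\le w$ for some $|y|\ge(k+1)\ell(n)$ is $\lesssim k^{-5/2}$. Take $k=Cn/\tau$ and a union bound over $r\in\tau\Z$. Outside an event of probability $\tau/2n$, all such points with $s\le w$ lie in cells of index at most $L=C'(n/\tau)^2$.

Next we define bad gates. For a gate with corners $a_\pm,a'_\pm$, let $\Pi$ be the set of points of $\H\times\R$ in the middle half of its slab and within distance $\ell(\tau)$ of the segment $[a_-,a'_-]$. Then $|\Pi|\ge\tau\ell(\tau)$. For $z'\in\Pi$ at time $r$, we may join $z'$ to times $r\pm\frac12$ by straight segments. Shear invariance and Lemma~\ref{lem:cons}(b) then give $\E\,\Gamma(a_\pm,a'_\pm;z')\lesssim w$. Call the gate bad if $\max_\pm\Gamma(a_\pm,a'_\pm;z')>\Theta w$ on more than half of $\Pi$. By Markov's inequality this has probability at most $p_0$ when $\Theta$ is large.

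Let $z$ be as in the statement, and follow a geodesic from $z$ to $b$. At every integer time it has $s\le s(z)\le w$, so its cells have index at most $L$. We apply Lemma~\ref{lem:peierls} with $K-3$ gates and every starting index $j$. If $K_0$ is large, then outside a further event of probability $\tau/2n$ the geodesic crosses a good gate before time $t+K\tau$. Let $a,a'$ be its positions at the two ends of that gate. Then $\Gamma(z,b;z')\le\Gamma(a,a';z')$, and by \eqref{eq:slack} half of $\Pi$ lies in $Z(z)$.
\end{proof}

\begin{lemma}\label{lem:plant}
For every $d>0$, we have $w^{1-\alpha}\,\E N_d(w)\lesssim K\,q(\tau)$.
\end{lemma}

\begin{proof}
Let $v=(\Theta+1)w$ and $z'=(r,x)\in\H\times\R$. Say that a point $z=(t,y)$ on a line, with $r-K\tau<t<r$, is \emph{attached} to $z'$ if:
\begin{enumerate}
\item[(1)] $P(z)+T(z,z')\ge P(z')-v$, and the same holds for $P^d$;
\item[(2)] some geodesic from $z$ to $z'$ collects no weight $\ge3v$.
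\end{enumerate}
Let $\Psi(z')$ be the total mass of the attached points for the measures $dD_t$. It depends only on the lines before time $r$. By (1), $|D_t(y)-D_r(x)|\le v$ for attached points, so $\Psi(z')\le2vK\tau$.

Call a point of $\eta$ \emph{strong} if its weight is at least $3v$ and deleting it lowers both $F$ and $F^d$ by at least $2v$. We claim that only the earliest strong point can have $\Psi>0$. Two strong points cannot share a line. Let $z_1$, at time $t_1$, be strong and earlier than a strong point $z'$. Every path to $z'$ that is within $v$ of $P(z')$ collects $z_1$. Otherwise, continuing it optimally would give a path within $v$ of $F$ that avoids $z_1$. The same holds for $P^d$. Now let $z=(t,y)$ satisfy (1).
\begin{itemize}
\item The case $t=t_1$ is impossible, since $P(z)+T(z,z')$ counts no weight at time $t$.
\item If $t<t_1$, every geodesic from $z$ to $z'$ collects $z_1$, so (2) fails.
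\item If $t>t_1$, the maximizers of $P(z)$ and $P^d(z)$ both collect $z_1$. So $D_t(y)=P^d(z_1)-P(z_1)$, and a level set of $D_t$ has no $dD_t$-mass.
\end{itemize}
This proves the claim. Hence the sum of $\Psi$ over the strong points is at most $2vK\tau$.

Put $\theta=\max(s,s^d)$. A point added at $z'$ is strong exactly when its weight is at least $\max(3v,\theta(z')+2v)$. The Mecke formula therefore gives
\begin{equation}\label{eq:star}
\E\int\Psi(z')\,\big(v+\theta(z')\big)^{-\alpha}dz'\lesssim vK\tau .
\end{equation}

We now bound $N_d(w)$. The last $K\tau$ lines, and the failure of the event of Lemma~\ref{lem:width}, contribute $\lesssim wK\tau$ to its mean. Consider any other point $z$ counted in $N_d(w)$. For $z'\in Z(z)$,
\begin{equation}\label{eq:via}
P(z)+T(z,z')+T(z',b)\ge F-v,
\end{equation}
and likewise for $P^d,F^d$. Thus $\theta(z')\le v$ and (1) holds. There are two cases.

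\emph{Case 1: (2) holds for every $z'\in Z(z)$.} Then $z$ is attached to a set of points $z'$ of measure at least $\tau\ell(\tau)/4$, all with $\theta(z')\le v$. By \eqref{eq:star}, such points $z$ have expected total mass $\lesssim v^\alpha\cdot vK\tau/(\tau\ell(\tau))$.

\emph{Case 2: a geodesic from $z$ to some $z'\in Z(z)$ collects a weight $\ge3v$.} Let $(z'',W)$ be the first such point on it. By \eqref{eq:via}, $P(z)+T(z,z'')+W+T(z'',b)\ge F-v$, and likewise for $P^d,F^d$. It follows that $z$ is attached to $z''$, and that $\theta(z'')\le W+v$ in the environment $\eta\setminus z''$. By the Mecke formula and \eqref{eq:star}, such points $z$ have expected total mass at most
\[
\E\int\Psi(z'')\,\mu\big([\max(3v,\theta(z'')-v),\infty)\big)\,dz''\lesssim vK\tau .
\]

Altogether $\E N_d(w)\lesssim K(w\tau+w^{1+\alpha}/\ell(\tau))$. By \eqref{eq:area} the second term dominates, and $w^2/\ell(\tau)=q(\tau)$.
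\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:H}]
We argue by induction. If $q(n)=C_*n$, then $(\mathrm H_n)$ follows from Lemma~\ref{lem:ibp}. So assume $q(n)=An^\kappa$, which forces $n\ge(A/C_*)^{1/(1-\kappa)}$. By stationarity we may take $J=[0,h]$.

Let $R\ge2$, and consider the powers of two $\tau\in[4,n/R]$. Since $N_d$ is increasing, Lemma~\ref{lem:plant} shows that the weights in $(\sigma(\tau/2),\sigma(\tau)]$ contribute $\lesssim q(\tau)\log(2n/\tau)$ to $\int w\,\E N_d(w)\mu(dw)$. For $\tau=4$ the same bound covers all weights up to $\sigma(4)$, because $\sigma(4)\lesssim1$. As $q(\tau)\le q(n)(\tau/n)^\kappa$, the sum over $\tau$ is $\lesssim R^{-\kappa/2}q(n)$.

The remaining weights exceed $\sigma(n)/2R$. For them we use $N_d(w)\le2wn$, and $1+\chi(2-\alpha)=\kappa$. They contribute
\[
\lesssim n\big(\sigma(n)/R\big)^{2-\alpha}\le R^\alpha n^\kappa=R^\alpha A^{-1}q(n).
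\]
Choose $R$ large, and then $A$ large. The total is then at most $q(n)/2$, and Lemma~\ref{lem:ibp} gives $(\mathrm H_n)$.
\end{proof}

From now on $A$ is fixed.

\subsection{Conclusion}
\emph{Transversal fluctuations.} Bisect $[0,n]$ repeatedly at integer times. Generation $j$ has at most $2^j$ intervals, and those still to be split have length $\lesssim2^{-j}n$. Put $b_0=0$ and $b_{j+1}=b_j+\frac14kn^\xi(j+1)^{-2}$. Suppose that $\gamma_n\le b_j$ at the times of generation $j$, and that $\gamma_n>b_{j+1}$ at one of the new times. By Lemma~\ref{lem:cons}(c), this has probability $\lesssim2^j(k2^{j\xi}(j+1)^{-2})^{-5/2}$. Since $\xi>2/3$, the sum over $j$ is $\lesssim k^{-5/2}$. So $|\gamma_n|\le kn^\xi/2$ at all integer times, with the required probability.

On that event, a visit to a point $(t,x)$ on a line with $|x|>kn^\xi$ needs a weight at least $x^2$. Such a point exists with probability $\lesssim n(kn^\xi)^{1-2\alpha}\le k^{-3}$. This proves the second bound in \eqref{eq:scales}.

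By shear invariance the same bound holds around any segment. It also holds for endpoints with times in $\frac12\Z$. Indeed such a geodesic cannot cross twice the geodesics between integer-time endpoints shifted by $\pm2kn^\xi$.

\emph{The passage time.} Let $T'$ be the passage time from $(0,3kn^\xi)$ to $(n,3kn^\xi)$. Two uses of $(\mathrm H_n)$ give $\|T_n-T'\|_2\lesssim\sqrt k\,n^\chi$. With probability $1-O(k^{-5/2})$, the variables $T_n$ and $T'$ equal their restrictions to two disjoint strips, and these restrictions are i.i.d. So, for an independent copy $\hat T$ of $T_n$,
\[
\P\big(|T_n-\hat T|>\lambda n^\chi\big)\lesssim k^{-5/2}+k\lambda^{-2}.
\]
With $k=\lambda^{4/7}$ the right side is integrable in $\lambda$, so $\E|T_n-e(n)|\lesssim n^\chi$. The sequence $e$ is superadditive; let $f=\lim e(n)/n$. Lemma~\ref{lem:cons}(b) and $\chi<1$ give
\[
0\le fn-e(n)\lesssim\sum_{j\ge0}2^{-j}(2^jn)^\chi\lesssim n^\chi .
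\]
This proves \eqref{eq:scales} for every admissible $\mu$, with $f=f(\mu)\lesssim1$.

\emph{The scales are attained.} For $\Lambda\ge1$ let $B_\Lambda=(\H\cap[n/3,2n/3])\times[\Lambda n^\xi,2\Lambda n^\xi]$. For $z\in B_\Lambda$ put $T^z=T((0,0),z)+T(z,b)$, and let $\gamma^z$ be the corresponding path. By the bounds above,
\begin{equation}\label{eq:far}
\E(T_n-T^z)\lesssim\Lambda^2n^\chi,\qquad
\P\big(\gamma^z\ge\Lambda n^\xi/4\text{ on }[n/4,3n/4]\big)\ge1-C\Lambda^{-5/2}.
\end{equation}
If we add a point $(z,w)$ with $w>T_n-T^z$, the geodesic becomes $\gamma^z$ and the passage time becomes $T^z+w$.

We also use the following \emph{planting principle}. Fix $\Lambda$ and $c>0$. Let $E$ be an event such that, for every $z\in B_\Lambda$,
\begin{equation}\label{eq:principle}
\int_{cn^\chi}^\infty\P\big(\eta\cup\{(z,w)\}\in E\big)\,\mu(dw)\ge c\,n^{-\alpha\chi}.
\end{equation}
Then $\P(E)$ is bounded below, uniformly in large $n$. To see this, let $N$ count the points of $B_\Lambda$ with weight at least $cn^\chi$. It is a Poisson variable with bounded mean, because $\alpha\chi=1+\xi$. The Mecke formula bounds $\E[N\ind_E]$ from below, and we apply the Cauchy--Schwarz inequality.

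Take $\Lambda\ge4k$ large, and plant weights that are a large multiple of $n^\chi$. By \eqref{eq:scales} and \eqref{eq:far}, the principle gives the last statement of Theorem~\ref{thm:scales}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:transition}

\subsection{Ideas of the proof}
The geodesic collects about $nw^{-1/\chi}$ weights of size $w$. The sum of their squares is dominated by the largest weights if $\chi>1/2$, and part (i) follows from the Poincar\'e inequality.

For part (ii) we resample a fraction $\varrho=\delta n^{2\chi-1}$ of the bounded weights. Over a time $m$ this changes passage times by about $\sqrt{\varrho m}$. When $\chi<1/2$ this is much less than $m^\chi$, at every scale $m\le n$. We deduce that most of the geodesic does not move. The fresh weights along it then add a fluctuation of order $\sqrt{\varrho n}=\sqrt\delta\,n^\chi$.

From now on $\mu([w,\infty))=w^{-\alpha}$. For a square-integrable functional $G$ of a Poisson process with intensity $\nu$, let $\mathsf D G$ be the change in $G$ caused by adding one point. We use the bounds \cite[Chapter 18]{LP}
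\begin{equation}\label{eq:poincare}
\int(\E\,\mathsf DG)^2\,d\nu\le\Var G\le\int\E(\mathsf DG)^2\,d\nu .
\end{equation}

\subsection{The weights collected by a geodesic}

\begin{lemma}\label{lem:count}
For $1\le w\le n^\chi$, the expected sum of the weights $\ge w$ collected by $\gamma_n$ is $\lesssim nw^{1-1/\chi}$.
\end{lemma}

\begin{proof}
Double all weights $\ge w$. The new intensity is admissible, and we mark its quantities with $+$. The sum in question is at most $T_n^+-T_n$, whose mean is at most $n(f^+-f)+Cn^\chi$. Since $n^\chi\le nw^{1-1/\chi}$, it suffices to show that $f^+-f\lesssim w^{1-1/\chi}$. This is clear for bounded $w$.

For large $w$, let $\tau=\lfloor\eps w^{1/\chi}\rfloor$. We have $T^+_\tau=T_\tau$ unless $\gamma_\tau^+$ leaves the strip $|x|\le k\tau^\xi$ or this strip contains a weight $\ge w$. Taking $k$ large and then $\eps$ small gives $\P(T_\tau^+=T_\tau)\ge1/2$. By \eqref{eq:scales} for both intensities, $(f^+-f)\tau\lesssim\tau^\chi$.
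\end{proof}

\begin{lemma}\label{lem:stiff}
There are $\eps_0>0$ and $\tau_0$ such that, for $\tau\ge\tau_0$ and every gate at scale $\tau$, the following event has probability at most $p_0$: some geodesic across the gate collects no weight larger than $\eps_0\tau^\chi$.
\end{lemma}

\begin{proof}
Let $w=\eps_0\tau^\chi$. For $\vartheta\in[\frac12,1]$, multiply the intensity of the weights larger than $w$ by $\vartheta$. These intensities are admissible. Write $e_\vartheta$ for the mean passage time, and let $m\asymp\tau$. By the Mecke formula, with $s$ the slack for $J=\{0\}$ and duration $m$,
\[
\partial_\vartheta e_\vartheta(m)=\iint\ind_{\{W>w\}}\,\E\big(W-s(z)\big)_+dz\,\mu(dW)\ge\tfrac12w^{1-\alpha}\,\E\big|\{z:s(z)\le w/2\}\big| .
\]
Apply Lemma~\ref{lem:width} with duration $m$ and a scale $\tau'\asymp w^{1/\chi}$ such that $\Theta\sigma(\tau')\le w/2$. Here $K\asymp\log(1/\eps_0)$. Use it at the positions of the geodesic at times $K\tau',2K\tau',\dots$, where $s=0$. The sets $Z(z)$ so obtained are disjoint and contained in $\{s\le w/2\}$. So this set has expected measure $\gtrsim m\,\ell(\tau')/K$. Since $\alpha\chi=1+\xi$, we obtain
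\begin{equation}\label{eq:gain}
e_1(m)-e_{1/2}(m)\gtrsim\frac{\eps_0^{1-1/\chi}}{\log(1/\eps_0)}\,\tau^\chi .
\end{equation}
The prefactor tends to infinity as $\eps_0\to0$.

Now delete each weight larger than $w$ with probability $1/2$, and write $T',\Gamma'$ for the resulting quantities. Let $z_1,z_2$ be points of the segment $[a_-,a'_-]$, at integer times close to one third and two thirds of the slab. For $a,a'$ in the two cells of the gate,
\[
T(a,a')-T'(a,a')\ge T(z_1,z_2)-T'(z_1,z_2)-\Gamma'(a,a';z_1)-\Gamma'(z_1,a';z_2).
\]
By \eqref{eq:slack} and Lemma~\ref{lem:cons}(b), the suprema of the two slacks over $a,a'$ have mean $\lesssim\tau^\chi$. By \eqref{eq:scales}, $T(z_1,z_2)-T'(z_1,z_2)$ is within $O(\tau^\chi)$ in $L^1$ of the left side of \eqref{eq:gain}. So if $\eps_0$ is small, then with probability at least $1-p_0$ we have $T(a,a')>T'(a,a')$ for all $a,a'$. On this event every geodesic across the gate collects a weight larger than $w$.
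\end{proof}

\subsection{Case $\alpha<7/2$}
Condition on the weights larger than $u$. Deleting a point lowers $T_n$ by at most its weight, and only if the point is on $\gamma_n$. So \eqref{eq:poincare}, the Mecke formula and Lemma~\ref{lem:count} give
\[
\E(T_n-\tilde T_n)^2\le2\,\E\sum_{z\in\gamma_n}w_z^2\ind_{\{w_z\le u\}}\lesssim n\Big(1+\int_1^uw^{1-1/\chi}dw\Big)\lesssim nu^{2-1/\chi}.
\]
We used that $2-1/\chi=(7-2\alpha)/3>0$. Since $nu^{2-1/\chi}=n^{2\chi}(u/n^\chi)^{2-1/\chi}$, this is the first bound of (i).

For the second we combine convexity with a shear, in the spirit of \cite{DEHP}. Let
\[
T^{(\lambda)}=\max_\gamma\big\{\pi(\gamma)-\ent(\gamma)+\lambda\gamma(t)\big\},
\]
over paths from $(0,0)$ to $(n,0)$. Completing the square shows that $T^{(\lambda)}-\lambda^2t(n-t)/4n$ is the value of $T_n$ in an environment sheared by a tent function. This shear preserves the joint law of $(\eta,\tilde\eta)$. For $\lambda>0$ we have $\lambda\gamma_n(t)\le T^{(\lambda)}-T_n$ and $\lambda\tilde\gamma_n(t)\ge\tilde T_n-\tilde T^{(-\lambda)}$. Hence
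\[
\lambda\big(\gamma_n(t)-\tilde\gamma_n(t)\big)\le\big(T^{(\lambda)}+T^{(-\lambda)}-2T_n\big)+|T_n-\tilde T_n|+\big|T^{(-\lambda)}-\tilde T^{(-\lambda)}\big| .
\]
The first bracket is nonnegative and has mean at most $\lambda^2n/8$. Optimizing over $\lambda$ gives $\E|\gamma_n(t)-\tilde\gamma_n(t)|\lesssim(n\,\E|T_n-\tilde T_n|)^{1/2}$, which completes (i). \qed

\subsection{Stability of the geodesic}
Let $\alpha>7/2$, so that $\chi<1/2$. Fix $w_0$, and put $\varrho=\delta n^{2\chi-1}$; note that $2\chi-1=-\frac{2\alpha-7}{2\alpha-1}$. Constants may now depend on $w_0$, but not on $\delta$.

Delete each point of weight at most $w_0$ with probability $\varrho$, and call the result $\eta_0$. Then add an independent Poisson sample with the intensity of the deleted points, and call the result $\eta^\varrho$. Given $\eta_0$, the environments $\eta$ and $\eta^\varrho$ are i.i.d. We mark quantities computed in $\eta^\varrho$ with the superscript $\varrho$.

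\begin{lemma}\label{lem:moment}
Suppose that the resampling is performed on at most $m$ given lines. For every integer $p\ge2$, the resulting change in $T_n$ has $L^p$ norm at most $C_p(\sqrt{\varrho m}+1)$. The same holds for $T^z$.
\end{lemma}

\begin{proof}
We use \cite[Theorems 2 and 4]{BBLM}. Let $G$ be a function of independent variables, and let $G^{(i)}$ be its value after the $i$-th variable is resampled. Suppose that $|G-G^{(i)}|\le M$. Let $V$ be the conditional mean of $\sum_i(G-G^{(i)})_+^2$ given the original variables. Then $\|G-\E G\|_p\le C_p(\|V\|_{p/2}^{1/2}+M)$.

Apply this given $\eta_0$, the variables being the sets of deleted points on the $m$ lines. A path collects at most one point on each line, so we can take $M=w_0$. Also $V\le w_0^2N$, where $N$ is the number of deleted points on the optimal path in $\eta$. Given $\eta$, the variable $N$ is binomial with at most $m$ trials and parameter $\varrho$.
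\end{proof}

\begin{proposition}\label{prop:stable}
Let $\delta$ be small and $n\ge n_0(\delta)$. For every $t\in\H\cap(0,n)$, the geodesics $\gamma_n$ and $\gamma_n^\varrho$ coincide on $[t-\frac12,t+\frac12]$ with probability at least $1-C\delta^{1/16}$.
\end{proposition}

\begin{proof}
Let $m_0=\lceil\delta^{1/2}/\varrho\rceil$. We perform the resampling in steps. We first treat the lines within distance $m_0$ of $t$. Then, for $m=m_0,2m_0,4m_0,\dots$ up to $n$, we treat the lines at distance in $(m,2m]$. Every intermediate environment has the law of $\eta$.

The first step changes the geodesic only if the old geodesic collects a deleted point or the new one collects an added point. This has probability $\lesssim\varrho m_0\lesssim\delta^{1/2}$.

Consider the step with parameter $m$. Call the two environments $\omega,\omega'$ and their geodesics $\gamma,\gamma'$. Put
\[
\eps=\delta^{1/4}(m/n)^{1/2-\chi},
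\]
so that $n/m\le\eps^{-C}$. We show that $\gamma$ and $\gamma'$ differ on $[t-\frac12,t+\frac12]$ with probability $\lesssim\eps^{1/4}$. Since $\chi<1/2$, these bounds sum to $O(\delta^{1/16})$, which proves the proposition.

The two environments agree on $[t-m,t+m]$. If $\gamma$ and $\gamma'$ meet both in $[t-m,t-\frac12]$ and in $[t+\frac12,t+m]$, then they coincide in between, by uniqueness of geodesics. Otherwise they are disjoint on one of these two intervals, call it $I$. They share their endpoints, so $I\subset(0,n)$. We fix $I$ and bound the probability that they are disjoint on it.

Let $K=\lceil K_1\log(1/\eps)\rceil$ with $K_1$ a large constant, $\tau=\lfloor m/(K+5)\rfloor$ and $w=\eps_0\tau^\chi$. For small $\delta$ and large $n$ we have $\tau\ge\tau_0$, $w>w_0$ and $w\ge\eps^{1/4}m^\chi$. For a point $z$ of $\omega$, define its \emph{gap} $g_z=T_n(\omega)-T_n(\omega\setminus z)$, and define $g'_z$ in the same way from $\omega'$. We exclude four events.

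\emph{(1) The geodesic $\gamma$ leaves the strip $|x|\le n^\xi/\eps$.} By \eqref{eq:scales} this has probability $\lesssim\eps^{5/2}$.

\emph{(2) It stays in the strip, but collects no weight larger than $w$ during $I$.} Then it crosses $K$ consecutive gates that are bad in the sense of Lemma~\ref{lem:stiff}, starting from cells of index at most $L\lesssim K\eps^{-C}$. By Lemma~\ref{lem:peierls} this has probability at most $\eps$, if $K_1$ is large.

\emph{(3) The heaviest point $z_*$ collected by $\gamma$ during $I$ has weight larger than $w$, and $g_{z_*}\le\eps^{1/4}w$.} A point $(z,W)$ added during $I$ becomes this heaviest point, with $W>w$, exactly when $W>\theta(z)$. Here $\theta(z)$ is the maximum of $w$, of the slack $s(z)$, and of the weights collected during $I$ by the best path through $z$. The gap of the added point is $W-s(z)\ge W-\theta(z)$. For $\theta\ge w$ we have $\mu([\theta,\theta+\eps^{1/4}w])\le\alpha\eps^{1/4}\mu([\theta,\infty))$. By the Mecke formula, the event has probability at most
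\[
\alpha\eps^{1/4}\,\E\int\mu([\theta(z),\infty))\,dz\le\alpha\eps^{1/4},
\]
because there is at most one heaviest point.

\emph{(4) Some point $z$ in the strip, with time in $I$ and weight larger than $w$, has $|g_z-g'_z|\ge\eps^{1/4}w$.} Then either $\Delta=|T_n(\omega)-T_n(\omega')|$, or the same quantity with $z$ removed from both environments, is at least $\eps^{1/2}m^\chi/2$. The expected number of points $z$ in question is $\lesssim mn^\xi w^{-\alpha}/\eps\lesssim\eps^{-C}$. By the Mecke formula, the event has probability $\lesssim\eps^{-C}\,\P(\Delta\ge\eps^{1/2}m^\chi/2)$. Since $\varrho m\ge\delta^{1/2}$, Lemma~\ref{lem:moment} gives
\[
\|\Delta\|_p\le C_p\,\delta^{-1/4}\sqrt{\varrho m}=C_p\,\eps\,m^\chi .
\]
Taking $p$ large, the probability is $\lesssim\eps$.

Outside these four events we have $g'_{z_*}>0$. So $\gamma'$ also collects $z_*$, and the two geodesics are not disjoint on $I$.
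\end{proof}

\subsection{Case $\alpha>7/2$}
We first fix the constants. By Lemma~\ref{lem:count}, we can choose $w_0\ge16$ so that $\gamma_n$ collects on average at most $n/100$ weights $\ge w_0/4$. Choose $\delta$ so that the error in Proposition~\ref{prop:stable} is at most $1/100$. Choose $k$ so that $\P(\max|\gamma_n|>kn^\xi)\le1/100$.

Call $t\in\H\cap[n/4,3n/4]$ \emph{good} if, on $[t-\frac12,t+\frac12]$, the geodesics $\gamma_n$ and $\gamma_n^\varrho$ coincide, stay in $|x|\le kn^\xi$, and collect no weight $\ge w_0/4$. A fresh point a.s.\ does not lie on $\gamma_n$. So the expected number of good times is at least $n/4$.

Let $t$ be good, and let $y$ be within distance $1$ of the midpoint of $\gamma_n(t-\frac12)$ and $\gamma_n(t+\frac12)$. Rerouting the geodesic through $(t,y)$ on $[t-\frac12,t+\frac12]$ costs at most $w_0/4+4\le w_0/2$, in both environments. So adding at $(t,y)$ a weight in $[3w_0/4,w_0]$ raises both passage times by at least $w_0/4$.

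Let $\|\cdot\|$ be the norm of $L^2(\P\otimes dz\otimes\mu)$, with $(t,y,w)$ restricted to the region
\[
\mathcal R=\big\{n/4\le t\le3n/4,\ \ |y|\le kn^\xi+1,\ \ w\le w_0\big\}.
\]
Conditional independence gives $\E\big(\E[\mathsf DT_n\,|\,\eta_0]\big)^2=\E[\mathsf DT_n\,\mathsf DT_n^\varrho]$. We have therefore shown that
\begin{equation}\label{eq:chaos}
\big\|\E[\mathsf DT_n\,|\,\eta_0]\big\|^2\ge c_1n
\end{equation}
for a constant $c_1>0$.

\emph{The passage time.} Apply the lower bound in \eqref{eq:poincare} given $\eta_0$. The resampled points have intensity $\varrho\,dz\,\mu(dw)$ on $\{w\le w_0\}$, so
\[
\E(T_n-T_n^\varrho)^2=2\,\E\Var(T_n\,|\,\eta_0)\ge2c_1\varrho n=2c_1\delta n^{2\chi}.
\]
By Lemma~\ref{lem:moment}, the fourth moment is $\lesssim(\varrho n)^2$. The Paley--Zygmund inequality gives $\P(|T_n-T_n^\varrho|\ge cn^\chi)\ge c$.

\emph{The geodesic.} Let $z\in B_\Lambda$ and $G=T_n-T^z$. By the Mecke formula, $\|\mathsf DT^z\|^2$ is at most $w_0^2n$ times the probability that $\gamma^z$ visits $\mathcal R$. By \eqref{eq:far}, this is at most $c_1n/4$ when $\Lambda$ is large. Then \eqref{eq:chaos} gives $\|\E[\mathsf DG\,|\,\eta_0]\|^2\ge c_1n/4$. As before, and by exchangeability of $G$ and $G^\varrho$,
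\[
\P\big(G^\varrho\ge G+c_2n^\chi\big)\ge c_2,
\]
where $c_2>0$ does not depend on $z$ or on the large number $\Lambda$.

By \eqref{eq:scales} and \eqref{eq:far}, we can fix $\Lambda$, and then $C'$, so that with probability at least $c_2/2$ we have in addition
\[
\gamma^z(n/2)\ge\Lambda n^\xi/4,\qquad\max|\gamma_n^\varrho|\le\Lambda n^\xi/8,\qquad G\le C'n^\chi .
\]
On this event, add to both environments a point at $z$ with weight in $(G+c_2n^\chi/2,\,G+c_2n^\chi)$. This interval has $\mu$-measure $\gtrsim n^{-\alpha\chi}$. The geodesic in $\eta$ becomes $\gamma^z$, while the geodesic in $\eta^\varrho$ does not change. Points of weight larger than $w_0$ are common to $\eta$ and $\eta^\varrho$, so the planting principle \eqref{eq:principle} applies to the pair. It gives
\[
\P\big(|\gamma_n(n/2)-\gamma_n^\varrho(n/2)|\ge\Lambda n^\xi/8\big)\ge c .
\]

This proves the last statement of (ii). Finally let $u\ge w_0$. Given the weights larger than $u$, take $\tilde\eta$ independent of $(\eta,\eta^\varrho)$. Then $(\eta,\tilde\eta)$ and $(\eta^\varrho,\tilde\eta)$ have the same law. So, for any real functional $\Phi$ and any $x>0$,
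\[
\P\big(|\Phi(\eta)-\Phi(\eta^\varrho)|\ge2x\big)\le2\,\P\big(|\Phi(\eta)-\Phi(\tilde\eta)|\ge x\big).
\]
This completes the proof of (ii). \qed

\section{Proof of Corollary~\ref{cor:limit}}\label{sec:limit}

\subsection{Case $\alpha>7/2$}
Take $u=w_0$. Pass to a further subsequence along which the triples of $\eta$ and $\tilde\eta$ converge jointly. The two environments differ only in bounded weights, so their rescaled fields have the same limit $\cP$. We obtain two triples $(\cT,\mathcal X,\cP)$ and $(\tilde\cT,\tilde{\mathcal X},\cP)$ with the same law. If $\cT$ were a function of $\cP$, then $\tilde\cT$ would be the same function of $\cP$, and $\cT=\tilde\cT$ a.s. This contradicts Theorem~\ref{thm:main}(ii). The same argument applies to $\mathcal X$.

\subsection{Case $\alpha<7/2$}
Theorem~\ref{thm:main}(i) disposes of the small weights. It remains to show that the microscopic positions of the large weights do not matter.

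Fix $\Lambda$ and $\delta'>0$. Let $z,z'$ lie in $[\delta'n,(1-\delta')n]\times[-\Lambda n^\xi,\Lambda n^\xi]$, and suppose that they differ by at most $hn$ in time and $hn^\xi$ in space. We claim that the slack $s(z)=T_n-T^z$ satisfies
\begin{equation}\label{eq:modulus}
\lim_{h\to0}\ \limsup_{n\to\infty}\ \sup_{z,z'}\ n^{-\chi}\,\E|s(z)-s(z')|=0 .
\end{equation}
By time reversal it suffices to prove this for $U(t,x)=T((0,0),(t,x))-ft$ in place of $s$. At a fixed integer time $t$ it follows from $(\mathrm H_t)$. For integer times $t<t+r$,
\[
U(t+r,x)-U(t,x)\ge T\big((t,x),(t+r,x)\big)-fr .
\]
The right side has $L^1$ norm $\lesssim r^\chi$. By Lemma~\ref{lem:cons}(b), the left side has mean at most $C(\Lambda,\delta')(r/n)^{1/3}n^\chi$. So its $L^1$ norm is $o(n^\chi)$ as $r/n\to0$. For $t\in\H$, the value $T((0,0),(t,x))$ lies between its values at times $t\pm\frac12$. This proves \eqref{eq:modulus}.

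Now fix $\eps>0$. In rescaled coordinates, cut
\[
\mathcal A=[\delta',1-\delta']\times[-\Lambda,\Lambda]\times(\delta,1/\delta]
\]
into boxes of side at most $h$. Let $\mathbf N_n$ be the vector of the numbers of points of $\cP_n$ in these boxes. We produce a copy $\hat\eta$ of $\eta$, conditionally independent of $\eta$ given $\mathbf N_n$, in three steps. Each step preserves the law of the environment.

First, resample the weights below $\delta n^\chi$. By Theorem~\ref{thm:main}(i), this changes $T_n$ by $O(\delta^{(7-2\alpha)/6}n^\chi)$ in $L^1$.

Second, resample the other points outside $\mathcal A$. This changes $T_n$ only if one of the two geodesics collects such a point. For large $n$, that has probability $\lesssim\Lambda^{-5/2}+\Lambda\delta^\alpha+\Lambda\delta^{-\alpha}\delta'$.

Third, resample the points inside each box of $\mathcal A$, one box at a time, keeping their number. For small $h$, with high probability no box contains two points. Replacing a single point $(z,w)$ by $(z',w')$ changes $T_n$ by at most $|w-w'|+|s(z)-s(z')|$, the slack being computed without that point. The total intensity of $\mathcal A$ is bounded. So, by the Mecke formula and \eqref{eq:modulus}, the changes due to boxes with one point have total mean $o(n^\chi)$ as $n\to\infty$ and then $h\to0$.

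Choose $\Lambda$ large, and then $\delta$, $\delta'$ and $h$ small, in this order. For all large $n$ we get
\[
\P\big(|T_n(\eta)-T_n(\hat\eta)|>\eps n^\chi\big)\le\eps .
\]
The vector $\mathbf N_n$ is discrete, and it converges jointly with the triple to the corresponding vector of counts $\mathbf N$ of $\cP$. Hence two copies of $\cT$ that are conditionally independent given $\mathbf N$ differ by more than $\eps$ with probability at most $\eps$. It follows that $\cT$ is within $\eps$ of a function of $\mathbf N$ with probability at least $1-\eps$. As $\eps$ is arbitrary, $\cT$ is a.s.\ a measurable function of $\cP$. \qed

\end{document}
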